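\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Broken lines, rational curves, and a conjecture of Lang}
\author{Claude}
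\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Lang predicts that the images of abelian varieties are Zariski dense in every projective Calabi--Yau manifold. We prove this for the very general member of every one of Batyrev's families of toric Calabi--Yau hypersurfaces, in every dimension at least three, and for their very general smoothings. Under a mild numerical condition on the reflexive polytope, we prove that rational curves are Zariski dense in these hypersurfaces as well. The curves are lifted from broken lines on the base of the SYZ fibration. The main point is that the great circles on the boundary of a reflexive polytope are closed broken lines, and that by bending them one can steer a broken line from any generic state to any other.
\end{abstract}

\maketitle

\section{Introduction}

In Fukaya's account \cite{Fuk} of the SYZ conjecture, trees in the base of a torus fibration play two roles:
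\begin{itemize}
\item they are limits of holomorphic curves in a Calabi--Yau manifold, and
\item they index the corrections to the complex structure of the mirror.
\end{itemize}
Chan, Leung and Ma \cite{CLM} established a tropical form of the second role, by extracting consistent scattering diagrams from smoothings of maximally degenerate Calabi--Yau varieties. Behind the first role stands a more basic question: how many curves of low genus does a Calabi--Yau manifold contain? Lang \cite{Lang} conjectured that on a projective variety which is not of general type, the images of non-constant maps from abelian varieties are Zariski dense. On a simply connected projective Calabi--Yau manifold, rational curves alone are expected to be Zariski dense. See \cite{Voi} for a survey. In this paper we use the tropical geometry of the base to attack both questions for the hypersurfaces of Batyrev \cite{Bat}.

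Let $M$ and $N$ be dual lattices of rank $n+1$. Let $\Delta\subset M_\R$ be a reflexive polytope, so that
$$
\nabla=\{x\in N_\R : \pr{m}{x}\geq -1 \text{ for all } m\in\Delta\}
$$
is again a lattice polytope. A face $F$ of $\Delta$ has the dual face $F^*=\{x\in\nabla : \pr{m}{x}=-1\text{ for all }m\in F\}$. Let $Y_\Delta$ be the associated Gorenstein toric Fano variety. If $g$ is a Laurent polynomial with Newton polytope $\Delta$, the closure of a fiber $\{g=\lambda\}$ in $Y_\Delta$ is an anticanonical hypersurface of dimension $n$.

Our result on rational curves involves one numerical condition.

\begin{definition}\label{def:corner}
A \emph{corner} of $\Delta$ consists of a $2$-dimensional face $\Theta$, two adjacent edges $e'=[m_*,m']$ and $e''=[m_*,m'']$ of $\Theta$, and vertices
$$
u_0\in\Theta^*,\qquad u'\in (e')^*\setminus\Theta^*,\qquad u''\in (e'')^*\setminus\Theta^*
$$
of $\nabla$. It determines positive integers $b=\pr{m'}{u''}+1$ and $c=\pr{m''}{u'}+1$. The corner is \emph{wide} if $bc\geq 5$. It is \emph{smooth} if $[u_0,u']$ and $[u_0,u'']$ are edges of $\nabla$ of lattice length one.
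\end{definition}

A single wide corner anywhere on $\Delta$ will suffice. There is one if $\Delta$ is a simplex, if $Y_\Delta$ has Fano index at least $3$, or if the lattice lengths of two adjacent edges of some $2$-face have product at least $5$ (Example \ref{ex:wide}). Our main result is obtained by combining Theorems \ref{thm:tropical} and \ref{thm:lifting}.

\begin{theorem}\label{thm:main}
Let $n\geq3$, and let $g$ be any Laurent polynomial in $n+1$ variables whose Newton polytope $\Delta$ is reflexive. Let $\lambda\in\C$ be transcendental over the field generated by the coefficients of $g$, and let $X\subset Y_\Delta$ be the closure of $\{g=\lambda\}$.
\begin{enumerate}
\item The images of non-constant maps from elliptic curves are Zariski dense in $X$.
\item If $\Delta$ has a wide corner, then rational curves are Zariski dense in $X$.
\end{enumerate}
\end{theorem}

Both conclusions are birational invariants. So Lang's conjecture holds for the very general member of each of Batyrev's families, including the threefolds given by all $473{,}800{,}776$ polytopes of Kreuzer and Skarke \cite{KS}. No non-degeneracy is required of $g$. The theorem therefore also applies to the special Laurent polynomials with reflexive Newton polytope which occur as mirrors of Fano manifolds.

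The curves we construct move in families of the expected dimension, so they survive when $X$ is deformed out of the toric variety.

\begin{corollary}\label{cor:deformation}
Let $X$ be a very general anticanonical hypersurface in $Y_\Delta$, of dimension $n\geq 3$, or a projective crepant resolution of one. Consider a flat projective family of varieties over a smooth connected curve which has $X$ as a fiber. Then \textup{(1)} holds for the very general fiber, and so does \textup{(2)} if $\Delta$ has a smooth wide corner.
\end{corollary}

This reaches many non-toric examples of Picard number one. Statement (1) holds for the very general conifold smoothings of Batyrev and Kreuzer \cite{BK}. Both statements hold for very general Calabi--Yau complete intersections of any multidegree in projective space, and for very general anticanonical hypersurfaces in Grassmannians (Example \ref{ex:deformations}).

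The proof runs as follows. Take $\lambda=t^{-1}$ over the field of Puiseux series. The bounded part of the tropicalization of $\{g=t^{-1}\}$ is the sphere $B=\partial\nabla$, which is the base of the SYZ fibration \cite{HZ,GrBB}. Consider a map to the torus of the form
$$
z(s)=\gamma\prod_i (s-s^{(i)})^{u_i},
$$
where the $u_i$ are vertices of $\nabla$ with sum zero. Because $\Delta$ is reflexive, $g\circ z$ has at most simple poles at distinct points $s^{(i)}$. The curve lies in a fiber of $g$ exactly when these poles cancel, which is one equation for each $i$. Suppose the points $s^{(i)}$ form clusters of different valuations. The curve then tropicalizes to a polygonal path in $B$, with legs attached. When the path crosses a codimension two face of $\nabla$, its velocity changes by a vector whose negative lies in the cone over that face. We call such paths \emph{broken lines}.

One possible bend at a point $x$ is in the direction $-x$. This is motion under a central force, so the path stays in a plane and closes up. A broken line can therefore return to the same point as often as we please, and many small bends there add up to an arbitrary one. In \S\ref{sec:broken} we deduce that the position, the velocity and the transverse linearization of a broken line can all be prescribed. This gives closed broken lines whose return maps are non-degenerate, and these lift to elliptic curves.

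For a rational curve, both ends of the path must be capped off by discs. Since only integral bends can be lifted, the caps must emit very large velocities. We construct such caps at a wide corner in \S\ref{sec:caps}, and join two of them in \S\ref{sec:tropical}. The lifting is carried out in \S\ref{sec:lifting}.

\begin{remark}
In dimension two, projective K3 surfaces are covered by elliptic curves \cite{MM} and contain infinitely many rational curves \cite{CGL}. In dimension three, Clemens \cite{Cle} found infinitely many rigid rational curves on the very general quintic by specializing to curves on K3 surfaces, and statement (1) is immediate for varieties with a genus one fibration. According to recent work on Kobayashi's conjecture \cite{OAI,LSWZ}, every Calabi--Yau manifold contains an entire curve, but that argument does not produce algebraic curves on it. We know of no earlier argument which applies to all reflexive polytopes.

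Several of our tools have a history. Tropical curves with legs ending on the singular locus of $B$ were proposed as models for curves in $X$ by Gross \cite{GrSYZ}; see \cite{MR} for lines on the quintic. Broken lines were introduced in \cite{GrP2}, and ours are a version which bends only at the initial walls. The lifting follows the pattern of the correspondence theorems in \cite{NS,Spe}. The recursion in \S\ref{sec:caps} is that of rank two cluster algebras \cite{FZ}.
\end{remark}

\begin{remark}
We do not prove the existence of rational curves on an arbitrary maximally degenerating family of Calabi--Yau manifolds, since our use of great circles depends on the convex embedding of $B$. Statement (2) is not proved for polytopes without a wide corner, such as the $24$-cell. The method also says nothing about the countably many excluded values of $\lambda$.
\end{remark}

\section*{List of notations}

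\begin{center}
\begin{tabular}{lll}
$B$ & Not.~\ref{not:basic} & the boundary of $\nabla$\\
$L_y$, $T_\delta$ & \S\ref{subsec:def}, \S\ref{subsec:circles} & transvections attached to a ridge\\
$x_j$, $v_j$, $\beta_j$ & Def.~\ref{def:broken} & break points, velocities and bends\\
$A$ & Def.~\ref{def:broken} & transport along a broken line\\
$\theta$, $\Pi_\theta$, $\omega_\theta$ & \S\ref{subsec:circles} & a state, its plane and its bivector\\
$N'$, $\Lambda_e$, $K$ & \S\ref{subsec:saturation} & lattices governing integral bends\\
$w$, $\xi$ & \S\ref{subsec:caps} & velocity and conormal of a cap\\
$\KK$ & \S\ref{sec:lifting} & the field of Puiseux series in $t$ over $\C$
\end{tabular}
\end{center}

\begin{notation}\label{not:basic}
Throughout, $n\geq3$, $B=\partial\nabla$ and $g=\sum_{m\in\Delta\cap M}a_mz^m$. The \emph{facets} of $\nabla$ are the faces $m^*$ dual to the vertices of $\Delta$, and its \emph{ridges} are the faces $e^*$ dual to the edges of $\Delta$. A face of $\nabla$ of dimension at most $n-2$ is called \emph{small}. Spans are always linear spans. We write $T$ for the torus with character lattice $M$. For a scalar $a$ and $u\in N$, the point $a^u\in T$ is defined by $(a^u)^m=a^{\pr{m}{u}}$.
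\end{notation}

\section{Broken lines on the boundary of a reflexive polytope}\label{sec:broken}

\subsection{Broken lines}\label{subsec:def}

Let $e=[m,m']$ be an oriented edge of $\Delta$ and put $\bar e=m'-m$. The ridge $e^*$ separates the facets $m^*$ and $(m')^*$, and it spans the hyperplane $\bar e^\perp$. For $y\in e^*$ define $L_y\in\SL(N_\R)$ by
$$
L_y(v)=v+\pr{\bar e}{v}\,y .
$$
This map fixes the ridge pointwise and satisfies $m'\circ L_y=m$. So it carries the affine hull of $m^*$ to that of $(m')^*$.

\begin{definition}\label{def:broken}
Let $m_0,\dots,m_k$ be vertices of $\Delta$ such that each $e_j=[m_{j-1},m_j]$ is an edge. A \emph{broken line} of this type consists of points $x_0,\dots,x_{k+1}\in B$ and non-zero \emph{velocities} $v_j\in m_j^\perp$, $0\leq j\leq k$, such that:
\begin{enumerate}
\item $x_{j+1}=x_j+\tau_jv_j$ with $\tau_j>0$, and the open segment $(x_j,x_{j+1})$ lies in $\relint(m_j^*)$;
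\item for $1\leq j\leq k$, we have $x_j\in\relint(e_j^*)$, and the \emph{bend} $\beta_j=v_{j-1}-v_j$ equals $\kappa_jy_j$ for some $\kappa_j>0$ and $y_j\in\relint(e_j^*)$.
\end{enumerate}
Its \emph{transport} is $A=L_{y_k}\cdots L_{y_1}$. The broken line is \emph{integral} if the $x_j$ are rational, the $v_j$ lie in $N$, and each $\beta_j$ is a non-negative integral combination of the vertices of $e_j^*$.
\end{definition}

Pairing with $m_j$ gives $\kappa_j=-\pr{m_j}{v_{j-1}}$, so that $v_j=L_{y_j}v_{j-1}$. It follows that $Av_0=v_k$ and $m_k\circ A=m_0$, and that $A$ maps the line through the first segment to the line through the last one.

We will use two further facts. First, a broken line traversed backwards is a broken line, with transport $A^{-1}$. Second, the velocities lie in the rational vector space
\begin{equation}\label{eq:V}
V=\{(v_0,\dots,v_k) : v_j\in m_j^\perp,\ v_{j-1}-v_j\in\bar e_j^\perp\},
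\end{equation}
and the remaining conditions at $x_1,\dots,x_k$ are open. So we may perturb the velocities within $V$, and the initial line within the affine hull of $m_0^*$, without changing the type.

In the affine structure on $B$ which is obtained near a vertex $u$ by projecting along $u$, the choice $y_j=u$ is the straight continuation. The other choices are bends along the initial wall supported on $e_j^*$. We will not need this interpretation.

\subsection{Great circles and pivots}\label{subsec:circles}

A \emph{state} is a linearly independent tuple $\theta=(\theta_1,\dots,\theta_{n-1})$ in $M_\R$. The group $\SL(N_\R)$ acts transitively on states by $G\cdot\theta=\theta\circ G^{-1}$. The common kernel of the $\theta_i$ is a plane $\Pi_\theta\subset N_\R$. Fix a volume element. It identifies $\theta_1\wedge\dots\wedge\theta_{n-1}$ with a non-zero bivector $\omega_\theta\in\bigwedge^2\Pi_\theta$, and this identification is equivariant.

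A plane through the origin is \emph{generic} if it meets no small face, and a state is generic if its plane is. This is an open dense condition. For a generic state, the \emph{great circle} $\Pi_\theta\cap B$ is a polygon whose vertices lie in the relative interiors of ridges. At a point $x$ of this polygon in the interior of a facet $m^*$, the \emph{velocity of $\theta$} is the unique $v\in m^\perp$ with $x\wedge v=\omega_\theta$.

Suppose we follow the great circle with these velocities and arrive at a vertex $x\in e^*$, where $e=[m,m']$. Let $W_e=m^\perp\cap(m')^\perp$ be the tangent space of the ridge. For $\delta\in W_e$ put
$$
T_\delta(v)=v+\pr{\bar e}{v}\,\delta .
$$
Then $L_{x+\delta}=T_\delta L_x$, and $L_x\cdot\theta=\theta$ because $\theta$ vanishes on $x$. Hence, if we bend with $y=x+\delta$, we leave $x$ with the velocity of the state
\begin{equation}\label{eq:pivot}
L_{x+\delta}\cdot\theta=T_\delta\cdot\theta .
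\end{equation}
Taking $\delta=0$ at every vertex shows that a generic great circle is itself a broken line.

\begin{definition}
Let $\theta$ be generic and let $x\in e^*$ be a vertex of its great circle. A \emph{pivot} at $x$ replaces $\theta$ by $T_\delta\cdot\theta$, where $\delta\in W_e$ is any vector for which this state is generic.
\end{definition}

There is no smallness condition on $\delta$. The inverse of a pivot is a pivot, and a pivot does not change the direction in which the ridge is crossed at $x$. The planes $T_\delta\Pi_\theta$, $\delta\in W_e$, are exactly the planes through $x$ which are not contained in $\bar e^\perp$. So we can pivot to any generic plane through $x$.

\begin{lemma}\label{lem:pivot}
Let $x\in\relint(e^*)$, and suppose that the line $\R x$ meets no small face. Then generic planes are dense among the planes through $x$. Moreover, every pivot is realized by a broken line which goes finitely many times around great circles through the pivot point.
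\end{lemma}

\begin{proof}
Let $F$ be a small face, so that $\spn F$ has codimension at least two. If $x\notin\spn F$, a plane through $x$ which meets $F$ lies in the proper subspace $\R x+\spn F$. If $x\in\spn F$, such a plane lies in $\spn F$, because $\R x$ misses $F$. This proves the first claim.

The hypothesis on $x$ holds at any vertex of a generic great circle. So a pivot there can be written as a composition of pivots whose vectors $\delta$ are small enough that $x+\delta\in\relint(e^*)$. By \eqref{eq:pivot}, each of these is realized by going around the current great circle and then bending with $y=x+\delta$.
\end{proof}

\subsection{Transitivity}

\begin{lemma}\label{lem:lie}
The endomorphisms $\delta\otimes\bar e$, where $e$ is an edge of $\Delta$ and $\delta\in W_e$, generate the Lie algebra $\mathfrak{sl}(N_\R)$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra which they generate, and fix a vertex $m$ of $\Delta$. The edge vectors at $m$ span $M_\R$. Choose $n$ of them so that $\bar e_1,\dots,\bar e_n,m$ is a basis, and let $f_1,\dots,f_n,f_0$ be the dual basis. For $1\leq i\neq j\leq n$ we have $f_j\in W_{e_i}$. So $\mathfrak g$ contains the copy of $\mathfrak{sl}_n$ generated by the $f_j\otimes\bar e_i$.

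Some other edge vector at $m$ has the form $\bar e=e^\circ+am$, with $e^\circ$ in the span of the $\bar e_i$ and $a\neq0$. For $0\neq\delta\in W_e$, the element $\delta\otimes e^\circ$ lies in our copy of $\mathfrak{sl}_n$. Hence $\delta\otimes m\in\mathfrak g$, and taking brackets gives $m^\perp\otimes m\subset\mathfrak g$. Thus $\mathfrak g$ contains every traceless $E$ with $m\circ E=0$.

Finally, take a basis of $M_\R$ consisting of vertices. Every off-diagonal matrix unit for this basis annihilates one of these vertices, and so lies in $\mathfrak g$. These matrix units generate $\mathfrak{sl}(N_\R)$.
\end{proof}

\begin{prop}\label{prop:transitive}
Any two generic states $\theta$ and $\theta'$ are connected by a sequence of pivots. Consequently, given points of their great circles in the interiors of facets, there is a broken line from the first point to the second which starts with the velocity of $\theta$, ends with the velocity of $\theta'$, and satisfies $A\cdot\theta=\theta'$.
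\end{prop}

\begin{proof}
The second assertion follows from the first by Lemma \ref{lem:pivot} and \eqref{eq:pivot}. Call two generic states equivalent if they are connected by pivots.

\emph{Step 1: any ridge $f^*$ can be reached.} After one pivot we may assume that our plane is not contained in $\spn f^*$. Some vertex $x$ of the great circle then lies outside $\spn f^*$. The planes through $x$ which meet $\relint(f^*)$ form a non-empty open set. By Lemma \ref{lem:pivot}, we can pivot to the plane $\spn(x,x')$ for a dense set of points $x'\in f^*$.

\emph{Step 2: equivalence classes are open.} By Lemma \ref{lem:lie}, the complexifications of the groups $\{T_\delta:\delta\in W_e\}$ generate $\SL(N_\C)$. A group generated by closed connected subgroups is a finite product of them \cite[Prop.~2.2]{Bor}. So there is a sequence of edges $e_1,\dots,e_l$ for which the product map
\begin{equation}\label{eq:product}
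W_{e_1}\times\dots\times W_{e_l}\to\SL(N_\R),\qquad (\delta_1,\dots,\delta_l)\mapsto T_{\delta_l}\cdots T_{\delta_1},
\end{equation}
is a submersion on a dense open set. The same holds for any sequence containing this one as a subsequence. By Step 1, we can perform pivots at the ridges of such a sequence, starting from any generic state. The same pivots remain available when the $\delta_i$ are perturbed. Hence every class has non-empty interior. Each $T_\delta$ is a homeomorphism of the space of states, and a pivot which is available at a state is available nearby. So every class is open.

\emph{Step 3: changing the plane.} Let $\tilde x\in f^*$ be a vertex of the great circle of $\theta'$. By Step 1, $\theta$ is equivalent to a state whose plane passes through a point $x'\in f^*$ as close to $\tilde x$ as we wish. By Step 2, we may replace $\theta'$ by a nearby equivalent state whose plane contains $x'$. After a pivot at $x'$, we may therefore assume that $\Pi_\theta=\Pi_{\theta'}$.

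\emph{Step 4: changing the orientation.} The states with a given generic plane form two connected sets, distinguished by the sign of $\omega_\theta$. By Step 2, each of them lies in a single class. By Step 3, it remains to find one generic state which is equivalent to a state with the same plane and the opposite orientation. (This property is preserved by pivots, and by Step 2 it also passes to nearby planes.)

Choose general points $x_1,x_2,x_3$ in three different ridges of one facet, so that the three planes $\spn(x_i,x_j)$ are generic. Start with the great circle which enters the facet at $x_1$ and leaves at $x_2$. Pivot at $x_2$ to the plane $\spn(x_2,x_3)$. The new circle still leaves at $x_2$, so it enters at $x_3$. Pivot at $x_3$ to $\spn(x_3,x_1)$. This circle enters at $x_3$, so it leaves at $x_1$. Finally, pivot at $x_1$ to $\spn(x_1,x_2)$. We obtain the original circle, now leaving the facet at $x_1$.
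\end{proof}

\subsection{Saturation}\label{subsec:saturation}

We will need integral broken lines with prescribed initial and final velocities. We now show that a sufficiently long broken line presents no congruence obstruction to this.

Let $N'\subset N$ be the subgroup generated by the vertices of $\nabla$. For an edge $e$ of $\Delta$, let $\Lambda_e$ be the subgroup generated by the vertices of $e^*$, and let $D_e$ be the subgroup generated by their differences. Inside the space \eqref{eq:V} we have the full lattice
$$
V_\Z=\{(v_j)\in V : v_0\in N',\ v_{j-1}-v_j\in\Lambda_{e_j}\}.
$$
Let $K\subset N'\cap m_k^\perp$ be the group of last entries of the elements of $V_\Z$ with $v_0=0$. It depends only on the type of the broken line. We call the broken line \emph{saturated} if $K=N'\cap m_k^\perp$.

For a vertex $u$ of $e^*$, where $e=[m,m']$, the map $L_u$ is an isomorphism from $N'\cap m^\perp$ to $N'\cap(m')^\perp$. When a broken line is extended across $e^*$, the group $K$ is replaced by
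\begin{equation}\label{eq:K}
L_u(K+D_e).
\end{equation}
In particular the index of $K$ never increases, and an extension of a saturated broken line is saturated. For a saturated broken line the map
\begin{equation}\label{eq:ends}
V_\Z\to (N'\cap m_0^\perp)\oplus(N'\cap m_k^\perp),\qquad (v_j)\mapsto(v_0,v_k),
\end{equation}
is surjective.

\begin{lemma}\label{lem:saturated}
A broken line which ends on a generic great circle can be extended to a saturated broken line which ends on a generic great circle.
\end{lemma}

\begin{proof}
First extend by pivots at which \eqref{eq:product} is a submersion. Perturbing these pivots keeps the type and the initial velocity fixed, while the final velocity fills an open set. So $K$ now has finite index. Among all further extensions ending on a generic great circle, choose one for which the index is least. From then on the index is constant.

Suppose that this broken line has just entered a facet $m^*$ at a point $x$ of the ridge $f^*$. By \eqref{eq:K} and the constancy of the index, one turn around the current great circle changes $K$ by a fixed automorphism of $N'\cap m^\perp$. There are only finitely many subgroups of a given index, so $K$ is restored after a suitable number of turns. We may insert such turns in the proof of Lemma \ref{lem:pivot}. Thus we can perform any pivot at $x$ without changing $K$.

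In particular, we can leave $m^*$ through any ridge $e^*\neq f^*$, arriving there with the same group $K$. Since the index cannot drop, \eqref{eq:K} gives $D_e\subset K$. We also have $D_f\subset K$, because $f^*$ has just been crossed. Every edge of $m^*$ lies in a ridge, so $K$ contains all differences of vertices of $m^*$. Hence the group $K+\Z u$ is the same for all vertices $u$ of $m^*$. As $L_uv-v\in\Z u$ for $v\in N'$, this group does not change when we cross a ridge.

We can repeat this argument along any edge path of $\Delta$ which does not backtrack. Such paths reach every vertex, since the graph of $\Delta$ is $2$-connected. So $K+\Z u$ contains all vertices of $\nabla$ and equals $N'$. As $\pr{m}{u}=-1$, it follows that $K=N'\cap m^\perp$.
\end{proof}

\section{Caps at a wide corner}\label{sec:caps}

\subsection{A rank two recursion}

Let $b,c$ be positive integers with $bc\geq5$. Starting from $(p,q)=(1,0)$, apply alternately the substitutions $q\mapsto cp-q$ and $p\mapsto bq-p$. This gives the pairs
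\begin{equation}\label{eq:roots}
(1,0),\ (1,c),\ (bc-1,c),\ \dots
\end{equation}
After dividing $p$ by $\sqrt b$ and $q$ by $\sqrt c$, the recursion becomes $h_{i+1}=\sqrt{bc}\,h_i-h_{i-1}$. So all entries after the initial zero are positive, and they tend to infinity. Both substitutions preserve the form $cp^2-bc\,pq+bq^2$. Its discriminant $(bc-2)^2-4$ is not a square. Hence every limit direction of the sequence \eqref{eq:roots} has irrational slope.

\begin{lemma}\label{lem:recursion}
Let $\varphi,\psi\in\C[X]$ have degrees $b,c$ and non-zero constant terms, and let $(p,q)$ be one of the pairs \eqref{eq:roots}. Consider the non-zero polynomials $P,Q\in\C[s]$ of degrees $p,q$ satisfying
\begin{equation}\label{eq:cluster}
P\mid\varphi(Q),\qquad Q\mid\psi(P).
\end{equation}
The set of such pairs is a non-empty finite union of orbits of the group of affine substitutions in $s$. In each solution, $P$ and $Q$ are coprime.
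\end{lemma}

\begin{proof}
Coprimality follows from $\varphi(0)\neq0$. We prove the rest for all $\varphi,\psi$ at once, by induction along \eqref{eq:roots}. For $(p,q)=(1,0)$, the polynomial $P$ is any linear polynomial and $Q$ is a root of $\varphi$.

Suppose that $p>0$ and $QQ'=\psi(P)$. Then $QQ'\equiv\psi(0)$ modulo $P$. So $P$ divides $\varphi(Q)$ if and only if it divides $\tilde\varphi(Q')$, where
$$
\tilde\varphi(X)=X^b\varphi(\psi(0)/X).
$$
This polynomial again has degree $b$ and non-zero constant term, and $\varphi\mapsto\tilde\varphi$ is an involution up to a scalar. Thus $(P,Q)\mapsto(P,Q')$ is an equivariant bijection from the solutions for $(\varphi,\psi)$ of degrees $(p,q)$ to the solutions for $(\tilde\varphi,\psi)$ of degrees $(p,cp-q)$. The other substitution is treated in the same way.
\end{proof}

\subsection{Caps}\label{subsec:caps}

Fix a wide corner, with the notation of Definition \ref{def:corner}. We have
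\begin{equation}\label{eq:split}
N_\R=\spn\Theta^*\oplus\R u'\oplus\R u''.
\end{equation}
Pass to a subsequence of \eqref{eq:roots} whose directions converge to that of $(p_\infty,q_\infty)$. As the slope is irrational, the function $\pr{\cdot}{p_\infty u'+q_\infty u''}$ attains its maximum on $\Theta$ at a single vertex $m_0$. After discarding finitely many terms, the same is true of $\pr{\cdot}{pu'+qu''}$ for every pair $(p,q)$ in the subsequence. We call these pairs \emph{admissible}. For such a pair put
\begin{equation}\label{eq:w}
r=\pr{m_0}{pu'+qu''},\qquad w=-(pu'+qu''+ru_0)\in N'.
\end{equation}
Then $\pr{m_0}{w}=0$, while $\pr{m}{w}>0$ for all other $m\in\Theta$. So a ray with direction $w$ starting in $\relint(\Theta^*)$ enters the interior of the facet $m_0^*$. Let $\xi\in M_\R$ be a non-zero covector vanishing on $\Theta^*$ and on $w$. It is unique up to scale. The same formulas for $(p_\infty,q_\infty)$ define $w_\infty$ and $\xi_\infty$.

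\begin{definition}\label{def:cap}
Let $(p,q)$ be admissible. A \emph{cap} consists of $\gamma\in T(\C)$ and monic polynomials $P,Q,S$ of degrees $p,q,r$ such that $PQS$ divides
$$
H=\sum_{m\in\Theta\cap M}a_m\gamma^m\,P^{\pr{m}{u'}+1}\,Q^{\pr{m}{u''}+1}.
$$
\end{definition}

\begin{lemma}\label{lem:caps}
We have $r\geq0$, and caps exist. The points $\gamma$ which occur in caps form a finite union of cosets of the subtorus $\exp(\xi^\perp\otimes\C)$. The caps with a given $\gamma$ form a set of dimension one.
\end{lemma}

\begin{proof}
The polynomial $H$ has degree exactly $p+q+r$, with leading term coming from $m_0$. On $\Theta$, the exponent $\pr{m}{u'}+1$ vanishes exactly along $e'$, and $\pr{m}{u''}+1$ vanishes exactly along $e''$. Define
$$
\varphi(X)=\sum_{m\in e'\cap M}a_mX^{\pr{m}{u''}+1},\qquad
\psi(X)=\sum_{m\in e''\cap M}a_mX^{\pr{m}{u'}+1}.
$$
These have degrees $b$ and $c$, and constant term $a_{m_*}\neq0$.

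By \eqref{eq:split} we can write, in finitely many ways, $\gamma=\gamma_0\,\mu^{u'}\nu^{u''}$ with $\gamma_0$ in the subtorus corresponding to $\spn\Theta^*$. The value $\gamma_0^m$ is the same for all $m\in\Theta\cap M$. Reducing $H$ modulo $P$ and modulo $Q$, we see that $PQ$ divides $H$ if and only if $(\mu P,\nu Q)$ solves \eqref{eq:cluster}. Solutions exist by Lemma \ref{lem:recursion}. So $r\geq 0$, and $S$ is the monic multiple of $H/(PQ)$.

The substitution $s\mapsto\sigma s+\sigma'$ multiplies $(\mu,\nu)$ by $(\sigma^p,\sigma^q)$. So on each of the finitely many orbits, $\gamma$ runs through a coset of the subtorus corresponding to $\spn\Theta^*+\R(pu'+qu'')=\xi^\perp$, and $\sigma'$ is the one remaining parameter.
\end{proof}

\begin{example}\label{ex:wide}
The integers $b$ and $c$ are multiples of the lattice lengths of $e'$ and $e''$. So a corner is wide if the product of these lengths is at least $5$. If $Y_\Delta$ has Fano index at least $3$, all edges have length at least $3$, and every corner is wide. If $\Delta$ is a simplex, then $1/b$ and $1/c$ are the barycentric coordinates of the origin at $m'$ and $m''$. There are $n+2\geq5$ vertices, so some corner has $b\geq5$.
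\end{example}

\section{Closed and capped broken lines}\label{sec:tropical}

\begin{definition}\label{def:regular}
A broken line is \emph{closed} if $m_k=m_0$, $v_k=v_0$ and $x_{k+1}=x_0\in\relint(m_0^*)$. It is then \emph{regular} if $1$ is not an eigenvalue of $A$ on $m_0^\perp/\R v_0$.

Suppose that a wide corner has been fixed, and let $m_0$, $w$ and $\xi$ be as in \S\ref{subsec:caps} for some admissible pair. A broken line is \emph{capped} if it begins and ends in the facet $m_0^*$, its end points lie in $\relint(\Theta^*)$, and $v_0=-v_k=w$. It is then \emph{regular} if $\xi$ and $\xi\circ A$ are linearly independent.
\end{definition}

\begin{theorem}\label{thm:tropical}
Every non-empty open set $U\subset B$ meets a regular closed integral broken line. If $\Delta$ has a wide corner, then $U$ also meets a regular capped integral broken line.
\end{theorem}

\begin{proof}
\emph{Closed broken lines.} Take a generic state $\theta$ whose great circle meets $U$ in an interior point $x_0$ of a facet. Since $n-1\geq2$, there is a matrix in $\SL_{n-1}(\R)$ which does not have $1$ as an eigenvalue. Apply it to the entries of $\theta$ to get a state $\theta'$ with the same plane and the same bivector. Proposition \ref{prop:transitive} gives a closed broken line based at $x_0$ with $A\cdot\theta=\theta'$. It is regular, because the entries of $\theta$ form a basis of the dual of $m_0^\perp/\R v_0\cong N_\R/\Pi_\theta$.

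Perturb the velocities to a rational point of the subspace $\{v_k=v_0\}$ of $V$. The new transport is rational, and it acts on the affine space of lines with direction $v_0$ in the affine hull of $m_0^*$. By regularity it has a unique fixed line, which is rational and close to the original one. We obtain a regular closed broken line with rational data which meets $U$. Multiplying all velocities by a suitable positive integer makes it integral.

\smallskip
\emph{Capped broken lines: the limiting path.} We first work with the irrational velocity $w_\infty$. For $x_0\in\relint(\Theta^*)$, let $x_1$ be the point where the ray $x_0+\R_{>0}w_\infty$ leaves the facet $m_0^*$. These points $x_1$ form a piecewise linear set of dimension $n-2$ in $m_0^*\cap\xi_\infty^\perp$, disjoint from $\spn\Theta^*$. Suppose an open piece of this set lay in $\spn F$ for a small face $F$. By dimension it would span $\spn F$, which would then be a rational subspace of codimension two in $N_\R$ contained in $\xi_\infty^\perp$. But $\xi_\infty^\perp$ is not rational, so $\spn\Theta^*$ is the only such subspace, a contradiction.

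We may therefore choose $x_0$ so that $x_1$ lies in the span of no small face. Then $x_1$ is in the interior of a ridge. By Lemma \ref{lem:pivot} we can bend there, by a map $L=L_{y_1}$, onto a generic great circle. Represent the outgoing velocity by a state $\theta$ with $\theta_1=\xi_\infty\circ L^{-1}$. Let $\theta'$ be obtained from $\theta$ by interchanging its first two entries. It has the same great circle and the opposite velocity.

Using Lemma \ref{lem:saturated} and Proposition \ref{prop:transitive}, extend the broken line so that it becomes saturated, passes through $U$, and arrives in the state $\theta'$. Then return through $x_1$ to $x_0$ by reversing the initial piece. The result starts at $x_0$ with velocity $w_\infty$ and ends at $x_0$ with velocity $-w_\infty$. Its transport is $A=L^{-1}A'L$, where $\theta'\circ A'=\theta$. Hence
$$
\xi_\infty\circ A=\theta_1\circ A'L=\theta'_2\circ A'L=\theta_2\circ L ,
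$$
which is linearly independent of $\xi_\infty=\theta_1\circ L$. Let $v^\infty\in V$ be the sequence of velocities of this broken line.

\smallskip
\emph{Capped broken lines: integral approximation.} Let $w_i$ and $\xi_i$ belong to the $i$-th admissible pair. Choose real numbers $l_i\to\infty$ and normalizations such that $w_i/l_i\to w_\infty$ and $\xi_i\to\xi_\infty$. Since \eqref{eq:ends} is surjective, the elements of $V$ with $(v_0,v_k)=(w_i,-w_i)$ form an affine space at distance $o(l_i)$ from $l_iv^\infty$. This space meets $V_\Z$ in a translate of a full lattice which does not depend on $i$. So there are $v^i\in V_\Z$ with these end values and $v^i/l_i\to v^\infty$.

The $j$-th bend of $v^i$ lies in $\Lambda_{e_j}$. For large $i$ it is a real combination of all the vertices of $e_j^*$ with coefficients tending to infinity, since the limiting bend is interior to the cone over $e_j^*$. The integral solutions of this linear equation form a translate of a full lattice in the space of real solutions. So the bend is a non-negative integral combination of the vertices.

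It remains to choose the initial point. The transports $A_i$ converge to $A$. The final line passes through the affine hull of $\Theta^*$ exactly when the initial point $x$ satisfies
$$
\pr{\xi_i}{A_ix}=0 .
$$
The limit of this equation holds at $x_0$. It does not hold identically on $\Theta^*$: otherwise $\xi_\infty\circ A$, which vanishes on $w_\infty$, would be proportional to $\xi_\infty$. So for large $i$ there is a rational solution $x\in\relint(\Theta^*)$ close to $x_0$. The resulting broken line is integral, capped and regular, and it meets $U$.
\end{proof}

\section{From broken lines to algebraic curves}\label{sec:lifting}

Let $\KK$ be the field of Puiseux series in $t$ over $\C$, with $\val t=1$, and put
$$
X_\KK^\circ=\{g=t^{-1}\}\subset T_\KK .
$$

\begin{theorem}\label{thm:lifting}
A regular capped integral broken line is contained in the tropicalization of a rational curve in $X_\KK^\circ$. A regular closed integral broken line is contained in the tropicalization of a curve in $X_\KK^\circ$ which is dominated by an elliptic curve.
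\end{theorem}

The proof occupies \S\ref{subsec:bend}--\S\ref{subsec:elliptic}. We fix the broken line and write each bend as
$$
\beta_j=\sum_u n_{j,u}\,u,\qquad n_{j,u}\in\Z_{\geq0},\qquad \sum_un_{j,u}=\kappa_j,
$$
where $u$ runs over the vertices of $e_j^*$. Choose rational numbers $\rho_j$ with $\rho_{j+1}-\rho_j=\tau_j$, and put $s_j=t^{\rho_j}s$. Let $O=\C[[t^{1/D}]]$, where $D$ is a common denominator of the $\rho_j$ and the $x_j$.

We will solve equations to leading order and then appeal to the following fact.

\begin{lemma}\label{lem:krull}
Let $\mathcal A=O[[y_1,\dots,y_a]]$, and let $F_1,\dots,F_l$ lie in its maximal ideal. If $\mathcal A/(t^{1/D},F_1,\dots,F_l)$ has dimension $a-l$, then the $F_i$ have a common zero with coordinates of positive valuation in $\KK$. The zero locus has dimension $a-l$ at every such point.
\end{lemma}

\begin{proof}
The elements $F_1,\dots,F_l,t^{1/D}$ form a regular sequence. So $\mathcal A/(F_1,\dots,F_l)$ is flat over $O$ and has pure dimension $a-l+1$. Its quotient by a prime of coheight one which does not contain $t$ is a domain finite over $O$, and this embeds in $\KK$.
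\end{proof}

\subsection{The leading order equation at a bend}\label{subsec:bend}

The unknowns at the $j$-th bend are polynomials $P_{j,u}$ of degree $n_{j,u}$ with $P_{j,u}(0)=1$. Let $\pi_{j,u}$ be their leading coefficients. Given $\gamma_j\in T$, we put
\begin{equation}\label{eq:bend}
\begin{gathered}
R_j=\prod_uP_{j,u},\qquad
\gamma_{j+1}=\gamma_j\prod_u\pi_{j,u}^{\,u},\\
H_j(s)=\sum_{m\in e_j\cap M}a_m\gamma_j^m\,s^{-\pr{m}{v_{j-1}}}.
\end{gathered}
\end{equation}
Both $R_j$ and $H_j$ are polynomials of degree $\kappa_j$ with non-zero constant term.

\begin{lemma}\label{lem:bend}
The solutions over $\C$ of $R_j\mid H_j$ form finitely many branches, and there is at least one. Each branch is parametrized by $\log\gamma_j\in N_\C$, and on each of them
\begin{equation}\label{eq:linear}
\log\gamma_{j+1}=L_{y_j}(\log\gamma_j)+\mathrm{const},
\qquad
a_{m_j}\gamma_{j+1}^{m_j}=a_{m_{j-1}}\gamma_j^{m_{j-1}} .
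\end{equation}
\end{lemma}

\begin{proof}
If $m\in e_j$ and $i=-\pr{m}{v_{j-1}}$, then $m=m_{j-1}+(i/\kappa_j)\bar e_j$. Hence
$$
H_j(s)=\gamma_j^{m_{j-1}}\,h(\sigma s),\qquad \sigma=\exp\bigl(\pr{\bar e_j}{\log\gamma_j}/\kappa_j\bigr),
$$
for a fixed polynomial $h$. A branch is a way of distributing the roots of $h$ among the $P_{j,u}$. On a branch, $\pi_{j,u}$ is a constant multiple of $\sigma^{n_{j,u}}$. This gives the first formula, because $y_j=\beta_j/\kappa_j$. The second formula follows on comparing leading coefficients in $H_j=H_j(0)R_j$ and using $\pr{m_j}{u}=-1$.
\end{proof}

\subsection{Rational curves}\label{subsec:rational}

Suppose that the broken line is capped. As unknowns we take $\gamma_1\in T$, the $P_{j,u}$ for $1\leq j\leq k$, and two triples $P,Q,S$ and $\tilde P,\tilde Q,\tilde S$ of monic polynomials of degrees $p,q,r$. There are $n+1+E$ unknowns, where
$$
E=\sum_j\kappa_j+2(p+q+r).
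$$
Define a rational map from $\PP^1$ to $T$ by
\begin{multline}\label{eq:ansatz}
z(s)=t^{x_0}\gamma_1\;P(s_0)^{u'}Q(s_0)^{u''}S(s_0)^{u_0}\;\prod_{j=1}^k\prod_uP_{j,u}(s_j)^u\\
\times s_{k+1}^{\,v_k}\;\tilde P(s_{k+1}^{-1})^{u'}\,\tilde Q(s_{k+1}^{-1})^{u''}\,\tilde S(s_{k+1}^{-1})^{u_0}.
\end{multline}

We examine $g\circ z$ at each scale, writing $o(1)$ for terms of positive valuation. Consider the circle $\val s_j=0$, where $1\leq j\leq k$. There the earlier factors of \eqref{eq:ansatz} are dominated by their leading terms, and the later factors are $1+o(1)$. Since $v_0=w$ and $x_{i+1}=x_i+\tau_iv_i$, we get
\begin{equation}\label{eq:circle}
z=t^{x_j}\gamma_j\,s_j^{-v_{j-1}}\prod_uP_{j,u}(s_j)^u\,(1+o(1)).
\end{equation}
We have $\pr{m}{u}+1\geq0$ for all $m\in\Delta$. So $t\,g(z)R_j(s_j)$ has no poles on this circle. The monomial $z^m$ contributes to it with a factor $t^{1+\pr{m}{x_j}}$, whose exponent is non-negative and vanishes exactly for $m\in e_j$. Therefore
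\begin{equation}\label{eq:reduction}
t\,g(z)\,R_j(s_j)=H_j(s_j)+o(1).
\end{equation}
In the same way, $t\,g(z)\,(PQS)(s_0)$ has no poles on the disc $\val s_0\geq0$. As $x_0\in\relint(\Theta^*)$, it reduces to the polynomial $H$ of Definition \ref{def:cap}, with $\gamma=\gamma_1$. The same holds on the disc $\val s_{k+1}^{-1}\geq0$ for $\tilde P,\tilde Q,\tilde S$, with $\gamma=\gamma_{k+1}$.

We now impose $E+1$ equations. The first $E$ say that these $k+2$ functions are divisible by $R_j$, $PQS$ and $\tilde P\tilde Q\tilde S$ respectively. The last says that $t\,g(z)=1$ at one point $s_1=\sigma_0$, where $\sigma_0\in\C^*$ is general. To be precise, let $\mathcal A$ be the power series ring over $O$ in the unknowns, centered at a complex point. The left side of \eqref{eq:reduction} lies in the $t$-adic completion of $\mathcal A[s_j^{\pm1}]$. The quotient of this ring by $R_j$ is free of rank $\kappa_j$ over $\mathcal A$, so divisibility amounts to $\kappa_j$ equations in $\mathcal A$. The two discs are similar.

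Modulo $t^{1/D}$, the equations say that $R_j\mid H_j$ for all $j$, that $(\gamma_1,P,Q,S)$ and $(\gamma_{k+1},\tilde P,\tilde Q,\tilde S)$ are caps, and that $a_{m_0}\gamma_1^{m_0}=1$. Choose a branch at each bend and a coset for each cap. By Lemmas \ref{lem:bend} and \ref{lem:caps}, the remaining conditions prescribe the values of the three linear forms
$$
\xi,\qquad \xi\circ A,\qquad m_0
$$
on $\log\gamma_1$. These forms are independent. Indeed, the first two are independent by regularity and vanish at $x_0$, whereas $\pr{m_0}{x_0}=-1$. So solutions exist. Each cap contributes one more parameter, and the set of solutions has dimension
$$
(n+1-3)+2=n=(n+1+E)-(E+1).
$$

Lemma \ref{lem:krull} now gives a solution over $\KK$. For this solution $g\circ z$ has no poles on $\PP^1$, so it is the constant $t^{-1}$. When $-\val s=\rho$ lies strictly between $\rho_j$ and $\rho_{j+1}$, we have $\val z(s)=x_j+(\rho-\rho_j)v_j$. So the tropicalization of the image contains the broken line.

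\subsection{Elliptic curves}\label{subsec:elliptic}

Suppose that the broken line is closed. Put $\tau=\sum_{j=0}^k\tau_j$ and $E=\sum_{j=1}^k\kappa_j$. The unknowns are $\gamma_1$, the $P_{j,u}$ for $1\leq j\leq k$, and a unit $\zeta$. There are $n+2+E$ of them. Put $\mathsf q=t^\tau\zeta$. Keeping $s_1,\dots,s_k$, define $s_j$ and $P_{j,u}$ for all other $j\in\Z$ by $s_{j+k}=\mathsf q s_j$ and $P_{j+k,u}=P_{j,u}$. The product
\begin{equation}\label{eq:theta}
z(s)=t^{x_1}\gamma_1\,s_1^{-v_0}\;\prod_{j\geq1}\prod_uP_{j,u}(s_j)^u\;
\prod_{j\leq0}\prod_u\Bigl(\frac{P_{j,u}(s_j)}{\pi_{j,u}\,s_j^{n_{j,u}}}\Bigr)^{u}
\end{equation}
converges to a meromorphic map on the multiplicative group. Since the broken line is closed, $\sum_{j=1}^k\beta_j=0$, and summation by parts gives $\sum_{j=1}^k\rho_j\beta_j=-\tau v_0$. It follows that $z(\mathsf q s)=z(s)$ if and only if
\begin{equation}\label{eq:periodic}
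\gamma_{k+1}\,\zeta^{v_0}=\gamma_1 .
\end{equation}
In that case $z$ is a rational map on the Tate curve with parameter $\mathsf q$. The formulas \eqref{eq:circle} and \eqref{eq:reduction} hold as before.

One divisibility condition is now redundant, by the residue theorem, and we have to omit it. Choose $u$ with $n_{1,u}>0$. Write $P_{1,u}=(1-\alpha s_1)P'$, and use $\alpha$ and $P'$ as unknowns in place of $P_{1,u}$. We impose:
\begin{itemize}
\item the $n+1$ equations \eqref{eq:periodic};
\item divisibility of $t\,g(z)R_j$ by $R_j$ for $2\leq j\leq k$;
\item divisibility of $t\,g(z)R_1$ by $R_1/(1-\alpha s_1)$;
\item the equation $t\,g(z)=1$ at $s_1=\sigma_0$.
\end{itemize}
These are $n+1+E$ equations.

Modulo $t^{1/D}$, the third condition says that $H_1/H_1(0)$ is obtained from $R_1$ by replacing $\alpha$ with some $\alpha'$. The second formula in \eqref{eq:linear} then acquires a factor $\alpha'/\alpha$ for $j=1$, so that $\gamma_{k+1}^{m_0}=(\alpha'/\alpha)\gamma_1^{m_0}$. As $\pr{m_0}{v_0}=0$, equation \eqref{eq:periodic} forces $\alpha'=\alpha$. Thus the leading order equations are \eqref{eq:periodic}, the conditions $R_j\mid H_j$ for all $j$, and $a_{m_0}\gamma_1^{m_0}=1$. After a choice of branches they take the form
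$$
(A-1)\log\gamma_1+(\log\zeta)\,v_0=c_1,\qquad \pr{m_0}{\log\gamma_1}=c_2 .
$$
Here $c_1$ is defined modulo $2\pi iN$, and \eqref{eq:linear} shows that $\pr{m_0}{c_1}\in2\pi i\Z$. Since $m_0$ is primitive, we can take $c_1\in m_0^\perp\otimes\C$. By regularity, the left sides define a surjection from $N_\C\oplus\C$ onto $(m_0^\perp\otimes\C)\oplus\C$. So solutions exist, and they form a set of dimension $1=(n+2+E)-(n+1+E)$.

Lemma \ref{lem:krull} gives a solution over $\KK$. The function $g\circ z$ on the Tate curve has at most one simple pole, so it is the constant $t^{-1}$. The tropicalization contains the broken line as before. This completes the proof of Theorem \ref{thm:lifting}. \qed

\subsection{Zariski density}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first check that $X_\KK^\circ$ is irreducible. Otherwise Stein factorization and L\"uroth's theorem give $g=h\circ g_1$, where $g_1$ is a rational function on $T$ and $h$ is a rational function of degree at least two. If $h$ has two distinct poles, we may place them at $0$ and $\infty$. Then $g_1$ is a monomial, which is impossible as $\dim\Delta>1$. So we may assume that $h$ is a polynomial and $g_1$ a Laurent polynomial. Then $\Delta$ is $\deg h$ times a lattice polytope, which contradicts reflexivity.

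By Theorems \ref{thm:tropical} and \ref{thm:lifting}, the tropicalizations of the curves in question contain a dense subset of the $n$-dimensional set $B$. The tropicalization of a proper closed subvariety of $X_\KK^\circ$ is a polyhedral set of dimension less than $n$ \cite{BG}. So the curves are Zariski dense in $X_\KK^\circ$.

Let $k_0$ be the field generated by the coefficients of $g$. The fields $\KK$ and $\C$ are algebraically closed and have the same uncountable cardinality. Hence there is an isomorphism $\KK\to\C$ over $k_0$ which sends $t^{-1}$ to $\lambda$. It carries $X_\KK^\circ$ to $\{g=\lambda\}$, and it carries our curves to the curves required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deformation}]
We use the isomorphism $\KK\cong\C$ above to regard our curves as maps $f\colon C\to Y_\Delta$, where $C$ has genus $\mathsf g\in\{0,1\}$. Since $g$ is general, each $H_j$ has simple roots. So the polynomials $P_{j,u}$ are pairwise coprime. In a cap, $P$ and $Q$ are coprime. Hence $f$ meets only the torus, the orbits of codimension one, and possibly the orbits of the cones over $[u_0,u']$ and $[u_0,u'']$. For a smooth corner these cones are smooth. By Bertini's theorem, $f(C)$ lies in the smooth locus of the hypersurface, over which a crepant resolution is an isomorphism.

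In a smooth toric variety, a map which meets the torus is determined by the pullbacks of the toric divisors, up to a translation by $T$. So the maps near $f$ are again given by \eqref{eq:ansatz} or \eqref{eq:theta}. By Lemma \ref{lem:krull}, those with image in $X$ form a set of dimension $n$ in the first case and $1$ in the second. Up to automorphisms of the domain, the dimension is $(n-3)(1-\mathsf g)$ in both cases.

Standard deformation theory shows that the space of stable maps to the fibers of the family has dimension at least $(n-3)(1-\mathsf g)+1$ at $f$. Therefore $f$ deforms to the nearby fibers.

For each large $l$, Theorem \ref{thm:main} provides finitely many of our curves on which no non-zero section of $\mathcal O_X(l)$ vanishes identically. Their deformations have the same property on all but finitely many fibers. On a very general fiber this holds for all large $l$ at once, which is Zariski density.
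\end{proof}

\begin{example}\label{ex:deformations}
Let $u_0$ be a vertex of $\nabla$ all of whose edges have lattice length one. Take any $2$-face $\Theta$ with $u_0\in\Theta^*$, and any two adjacent edges of $\Theta$. Choosing $u'$ and $u''$ adjacent to $u_0$, we obtain a smooth corner. Such a vertex $u_0$ exists if $Y_\Delta$ is terminal, or if it has a prime toric divisor which is Cartier.

The Grassmannian of subspaces of $\C^l$ degenerates to a terminal Gorenstein toric Fano variety of index $l$ \cite{BCKS}. So both parts of Corollary \ref{cor:deformation} apply to its anticanonical hypersurfaces of dimension at least three.

Next consider Calabi--Yau complete intersections of degrees $2\leq d_1\leq\dots\leq d_l$ and dimension at least three in projective space. Specialize the first $l-1$ equations to
$$
X_0^{d_j}=\prod_{i\in I_j}X_i,
$$
where the $I_j$ are disjoint sets of $d_j$ non-zero indices. These define a Gorenstein toric Fano variety of index $d_l$, and the last equation cuts out an anticanonical hypersurface. There are $d_l-1\geq1$ unused coordinates, and each gives a prime toric Cartier divisor. The resulting smooth corner is wide if $d_l\geq3$. If all $d_j$ equal $2$, the facet dual to $u_0$ is twice a cross-polytope, and one finds $b=c=4$. So rational curves are Zariski dense in the very general complete intersection, whatever the multidegree.
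\end{example}

\end{document}
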